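\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amssymb,amsfonts,amsthm,amsmath,mathtools}
\usepackage[english]{babel}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\hP}{\widehat{\mathbb{P}}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
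\renewcommand{\epsilon}{\varepsilon}

\title{Biggins' Martingale Convergence without Homogeneity,\\ Multiplicative Chaos and Random Coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
An additive martingale of a branching process is uniformly integrable as soon as its conditional expectation given the spine stays bounded. We prove that this condition is also necessary, with no moment or homogeneity assumption. We deduce a solution to Kahane's non-degeneracy problem for infinitely divisible multiplicative chaos on $\R^d$, for arbitrary L\'evy characteristics and an arbitrary non-atomic reference measure. For log-correlated Gaussian fields, the answer is an upper function test for Brownian motion. The same comparison with trees gives a necessary and sufficient condition in Dvoretzky's covering problem for balls, cubes and all other convex shapes, in every dimension.
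\end{abstract}

\section{Introduction and main results}

Consider a population descending from a single ancestor, in which each individual has a type in some measurable space. Individuals reproduce independently and have at most countably many children. The law of the sequence of the types of the children depends only on the type of the parent. We are given a measurable function $h\geq 0$ of the type. Its value at an individual $v$ is denoted by $h_v$ and called the \emph{mass} of $v$. We assume that the ancestor has mass $1$, and that the expected total mass of the children of any individual equals the mass of that individual. Writing $|v|$ for the generation of $v$, the process
\[
W_n\coloneqq\sum_{|v|=n}h_v,\qquad n\geq 0,
\]
is then a nonnegative martingale, whose limit is denoted by $W_\infty$. The type may record the generation, the ancestral history, or a vertex of a given tree. So this setting contains branching random walks in varying environments as well as products of independent weights on arbitrary trees.

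For a homogeneous branching random walk, the classical criterion for $\E(W_\infty)=1$ is due to Biggins \cite{Big}; see Kahane and Peyri\`ere \cite{KP} for multiplicative cascades. It was completed by Alsmeyer and Iksanov \cite{AI}. Bertoin and Mallein \cite{BM} obtained its version for branching L\'evy processes, in terms of the characteristic triplet; see also \cite{IM}.

The proofs in \cite{AI,BM} rest on the spinal decomposition of \cite{LPP,Lyo97}, which we now recall. Under a new law $\hP$, the population has a distinguished line of descent $(\xi_n)_{n\geq0}$, called the spine. The reproduction law of $\xi_n$ is biased by the total mass of its children, and $\xi_{n+1}$ is chosen among these with probability proportional to its mass. All other individuals reproduce as usual. Let $\calS$ be the sigma-field generated by the spine and the types of its children. Then
\[
W^*_n\coloneqq\hE(W_n\mid\calS)=h_{\xi_n}+\sum_{k=1}^n\ \sum_{v\text{ sibling of }\xi_k}h_v,
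\]
and we set $W^*\coloneqq\sup_nW^*_n$.

It is well known that $W$ is uniformly integrable if $W^*<\infty$ $\hP$-a.s., and that it degenerates if the total mass of the children of $\xi_n$ is $\hP$-a.s.\ unbounded. In the homogeneous case, estimates for the random walk along the spine close the gap between these two statements. Without homogeneity a gap remains; see Biggins and Kyprianou \cite{BK} for general type spaces, and \cite{WW,BJ} for cascades. Our first result is that the sufficient condition is always the right one.

\begin{theorem}\label{T1}
The events $\{W_\infty<\infty\}$ and $\{W^*<\infty\}$ coincide $\hP$-a.s. Consequently,
\[
\E(W_\infty)=\hP(W^*<\infty).
\]
\end{theorem}

The difficulty is that the mean of the martingale issued from a sibling of the spine may be carried by a rare event. The siblings could then have infinite total mass and yet contribute little to $W_\infty$. We rule this out by observing that the spine itself would have to pass through infinitely many such individuals.

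\begin{remark}
Consider a Galton--Watson process in varying environment, in which the individuals of generation $n-1$ have offspring distributed as $\zeta_n$, with mean $a_n\in(0,\infty)$. Put $m_n=a_1\cdots a_n$ and $h_v=1/m_{|v|}$. Theorem~\ref{T1} and the three series theorem show that $\E(W_\infty)=1$ if
\[
\inf_nm_n>0\quad\text{and}\quad\sum_n\frac1{a_n}\,\E\Big(\zeta_n\min\Big(1,\frac{\zeta_n-1}{m_n}\Big)\Big)<\infty,
\]
and that $W_\infty=0$ a.s.\ otherwise.
\end{remark}

The argument is quantitative, and also decides when $W$ is bounded in $L^p$.

\begin{proposition}\label{P1}
For $p\in(1,2]$, there is a constant $C_p$ depending only on $p$ such that
\[
\sup_n\E(W_n^p)\leq\hE\big((W^*)^{p-1}\big)\leq C_p\sup_n\E(W_n^p).
\]
\end{proposition}

Our main purpose is to answer the same question in Euclidean space, where there is no tree. Kahane \cite{Kah85,Kah87} lets a product of independent random weights act on a measure, and his basic problem is to determine the measures for which the limit is non-degenerate. We consider infinitely divisible weights, as in \cite{BaMa,BaMu}, but we do not assume scale invariance.

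Identify $(z,r)\in\R^d\times(0,1]$ with the open ball of center $z$ and radius $r$. Let $\sigma^2(\dd r)$ be a measure on $(0,1]$ and $\Lambda(\dd r,\dd\ell)$ a measure on $(0,1]\times[-\infty,\infty)$, such that
\[
\sigma^2([\epsilon,1])+\int_{\{r\geq\epsilon\}}(\e^{\ell/2}-1)^2\Lambda(\dd r,\dd\ell)<\infty\qquad\text{for every }\epsilon>0.
\]
For $q\in(0,1]$, put
\[
\psi(q,\dd r)\coloneqq\frac{q(q-1)}2\sigma^2(\dd r)+\int_{\ell}\big(\e^{q\ell}-1-q(\e^\ell-1)\big)\Lambda(\dd r,\dd\ell).
\]
Call a Borel set $A$ of balls \emph{admissible} if its centers are bounded and its radii are bounded away from $0$. Write $|A_r|$ for the volume of $\{z:(z,r)\in A\}$. We consider the \emph{multiplicative noise} with characteristics $(\sigma^2,\Lambda)$, that is, the exponential of an independently scattered random measure \cite{RR}, possibly with killing. It is a family of nonnegative variables $U(A)$, indexed by admissible sets, such that the values on disjoint sets are independent and multiply, and
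\[
\E\big(U(A)^q\big)=\exp\int|A_r|\,\psi(q,\dd r).
\]
In particular $\E(U(A))=1$. Let $A_\epsilon(x)$ be the set of balls which contain $x$ and have radius at least $\epsilon$. Given a finite, non-atomic, compactly supported measure $\mu$ on $\R^d$, the total mass of the chaos is the martingale
\[
M_\epsilon\coloneqq\int U(A_\epsilon(x))\,\mu(\dd x),
\]
and we denote by $M_0$ its limit as $\epsilon\downarrow0$.

Let $\omega_d$ be the volume of the unit ball, and put $\theta_n(r)\coloneqq\omega_d(r-2^{-n})_+^d$ for $n\in\Z$. This is the volume of the set of centers of the balls of radius $r$ which contain a given ball of radius $2^{-n}$. The role of the spine is played by the positive process $(\widehat U_n)_{n\geq0}$ whose logarithm has independent increments, and whose law is given by
\[
\E\big(\widehat U_n^{\,q-1}\big)=\exp\int\theta_n(r)\,\psi(q,\dd r),\qquad q\in(0,1].
\]

\begin{theorem}\label{T2}
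Let $R$ be the set of points $x\in\R^d$ such that
\begin{equation}\label{crit}
\sum_{n\geq0}\mu\big(\{y:2^{-n-1}<|y-x|\leq2^{-n}\}\big)\,\widehat U_n<\infty\qquad\text{a.s.}
\end{equation}
Then $\E(M_0)=\mu(R)$. In particular, $M$ is uniformly integrable if and only if \eqref{crit} holds for $\mu$-almost every $x$, and $M_0=0$ a.s.\ if and only if \eqref{crit} fails for $\mu$-almost every $x$.
\end{theorem}

For log-correlated Gaussian fields, the known conditions compare the dimension of $\mu$ with $\gamma^2/2$, where $\gamma$ is the parameter of the chaos \cite{Kah85,Ber}. They do not decide the case of equality in general. The situation is similar for Mandelbrot cascades acting on a general measure; see Barral and Jin \cite{BJ}. The closest work at the critical dimension is that of Lacoin \cite{Lac}, who constructs a \emph{renormalized} chaos for singular measures under a condition involving the envelope of a Bessel process.

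Theorem~\ref{T2} settles the question for the chaos itself. Recall that $f$ is an \emph{upper function} for a standard Brownian motion $B$ if a.s.\ $B_t\leq f(t)$ for all large $t$.

\begin{corollary}\label{C1}
Let $(X_k)_{k\geq1}$ be continuous centered Gaussian fields on the support of $\mu$, with covariances $K_k$. Assume that for some constant $C$,
\[
\log^+\frac1{|x-y|\vee\epsilon}-C\leq K_k(x,y)\leq\log^+\frac1{|x-y|}+C,
\]
where the upper bound holds for all $k$, and the lower bound for every $\epsilon>0$ and all $k\geq k(\epsilon)$. Let $\gamma>0$ and
\[
f_x(t)\coloneqq\frac1\gamma\log\frac1{\mu(\{y:|y-x|\leq\e^{-t}\})}-\frac{\gamma t}2 .
\]
The variables $\int\exp(\gamma X_k(x)-\gamma^2K_k(x,x)/2)\,\mu(\dd x)$ are uniformly integrable if and only if $f_x$ is an upper function for $\mu$-almost every $x$. They tend to $0$ in probability if and only if, for $\mu$-almost every $x$, $f_x$ is not an upper function.
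\end{corollary}

The assumption covers Kahane's martingale approximations and the usual mollifications of a field with covariance $\log^+(1/|x-y|)+O(1)$. When $f_x(t)=\sqrt t\,\varphi(t)$ with $\varphi$ increasing to infinity, Kolmogorov's test turns the condition into $\int^\infty\varphi(t)\e^{-\varphi(t)^2/2}\,\dd t/t<\infty$.

At the other extreme, when $\sigma^2=0$ and $\Lambda$ is carried by $\{\ell=-\infty\}$, the chaos lives on the set left uncovered by a Poisson family of balls. This leads to the covering problem of Dvoretzky \cite{Dvo}. Let $\mathcal C\subset\R^d$ be a bounded open convex set of volume $1$ containing the origin. Let $r_1\geq r_2\geq\cdots$ be positive numbers tending to $0$, with $r_1\operatorname{diam}\mathcal C<1/2$, and let $(z_n)$ be independent uniform points of the torus $\T^d=\R^d/\Z^d$. Put
\[
k(\rho)\coloneqq\exp\sum_{n\geq1}(r_n-\rho)_+^d,\qquad\rho\geq0.
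\]

\begin{theorem}\label{T3}
A non-empty compact set $E\subset\T^d$ is a.s.\ covered by the sets $z_n+r_n\mathcal C$ if and only if
\[
\iint k(|x-y|)\,\eta(\dd x)\eta(\dd y)=\infty
\]
for every probability measure $\eta$ on $E$. In particular, the torus is a.s.\ covered if and only if
\[
\int_0^1\rho^{d-1}\exp\Big(\sum_{n\geq1}(r_n-\rho)_+^d\Big)\dd\rho=\infty.
\]
\end{theorem}

For $d=1$, this is due to Shepp \cite{She} for the circle and to Kahane \cite{Kah90} for compact subsets. Kahane also treated homothetic simplices in higher dimensions. That a measure of finite energy prevents covering is the classical second moment argument of Billard \cite{Bil}. To the best of our knowledge, the converse was open for balls and for cubes when $d\geq2$; see \cite{ElH,Kah00,BE} for partial results.

Theorems \ref{T2} and \ref{T3} both use a comparison with dyadic cascades, in the spirit of Kahane's convexity inequality \cite{Kah85}. For Theorem~\ref{T3}, it reduces the problem to Lyons' theorem on percolation on trees \cite{Lyo92} and to the comparison of energies on trees and in Euclidean space from \cite{BP,PP}. For Theorem~\ref{T2} more is needed. The comparison goes in one direction only, and it distorts distances by a constant factor, which may change $\widehat U_n$ by an unbounded factor. We use Theorem~\ref{T1} to prove that criterion \eqref{crit} is nonetheless insensitive to this distortion, for almost every $x$. We then conclude with a truncated second moment argument, of the kind used in \cite{Ber}.

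The proofs are given in the next section, in the order of the statements.

\section{Proofs}

We begin with some standard facts on the spinal decomposition; see \cite{Lyo97,BK}. The law of the first $n$ generations under $\hP$ has density $W_n$ with respect to $\P$. Hence $1/W_n$ is a $\hP$-supermartingale, and $W_n$ converges $\hP$-a.s.\ to a limit $W_\infty\in(0,\infty]$. On the sigma-field of the whole population, the measure $W_\infty\cdot\P$ is the restriction of $\hP$ to $\{W_\infty<\infty\}$. In particular, $\E(W_\infty)=\hP(W_\infty<\infty)$.

Write $Y_v$ for the limit of the total mass of the descendants of $v$ at generation $n$. Write $\P_s$ and $\hP_s$ for the laws of the population when the ancestor has type $s$, with $h(s)>0$. Given $K>0$, call such a type \emph{good} if $\hP_s(W_\infty\leq K)\geq1/2$, and \emph{bad} otherwise. For a good type, the facts above give
\begin{equation}\label{good}
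\E_s(W_\infty\wedge K)\geq\E_s(W_\infty;W_\infty\leq K)=h(s)\hP_s(W_\infty\leq K)\geq h(s)/2.
\end{equation}

Let $H_n$ be the total mass of the children of $\xi_n$, and $H_n'$ that of its bad children. Let $g$ be the total mass of all the good siblings of the spine, and put $\overline W=\sup_nW_n$. Then
\begin{equation}\label{split}
H_n\leq\overline W\qquad\text{and}\qquad W^*\leq\overline W+\sum_{n\geq0}H'_n+g.
\end{equation}
Given the first $n+1$ generations and $\xi_0,\dots,\xi_n$, the probability that $\xi_{n+1}$ is bad equals $H'_n/H_n$. Given $\calS$, the variables $Y_v$ attached to the siblings of the spine are independent and have the same laws as under $\P$. Their sum is at most $W_\infty$.

\begin{proof}[Proof of Theorem \ref{T1}]
By the conditional Fatou lemma, $\hE(W_\infty\mid\calS)\leq W^*$. So $W_\infty<\infty$ a.s.\ on $\{W^*<\infty\}$.

For the converse, fix $K$ and work on the event $\{W_\infty\leq K\}$, on which $\overline W<\infty$. By L\'evy's zero-one law, the conditional probability of this event, given the first $n$ generations and $\xi_0,\dots,\xi_n$, tends to $1$ on the event. Since $Y_{\xi_n}\leq W_\infty$, this conditional probability is at most $\hP_s(W_\infty\leq K)$, where $s$ is the type of $\xi_n$. Thus $\xi_n$ is good for all large $n$. L\'evy's extension of the Borel--Cantelli lemma now yields $\sum H'_n/H_n<\infty$, and therefore $\sum H'_n<\infty$.

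Next, apply the three series theorem conditionally on $\calS$. It shows that $\sum\hE(Y_v\wedge K\mid\calS)<\infty$ a.s.\ on $\{W_\infty<\infty\}$, where the sum is over the siblings of the spine. By \eqref{good}, this implies $g<\infty$. So $W^*<\infty$ by \eqref{split}, and it remains to let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
The first inequality follows from the identity $\E(W_n^p)=\hE(W_n^{p-1})$ and the conditional Jensen inequality. For the second, we may assume that $W$ is bounded in $L^p$, so that $\hE(W_\infty^{p-1})=\sup_n\E(W_n^p)$. Optional stopping for the supermartingale $1/W$ gives
\begin{equation}\label{max}
\hP(\overline W>K)\leq2\hP(W_\infty\geq K/2).
\end{equation}
For $p=2$ this suffices, because $\hE(W^*)\leq\hE(\overline W)+\sup_n\hE(W_n^*)$ and $\hE(W^*_n)=\E(W_n^2)$.

Let $p<2$, fix $K$, and let $N$ be the first $n$ such that $\xi_n$ is bad. Then $\hP(N<\infty)\leq2\hP(W_\infty>K)$, and $\sum_{n<N}H'_n/H_n$ has expectation at most $\hP(N<\infty)$. By Markov's inequality,
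\[
\hP\Big(\sum H'_n>K\Big)\leq2\hP(N<\infty)+\hP(\overline W>K).
\]
Further, conditional independence and \eqref{good} give $\hE(\e^{-W_\infty/K}\mid\calS)\leq\e^{-cg/K}$, with $c=(1-\e^{-1})/2$. This bounds $\hP(g>K)$ by a constant multiple of $\hE(1-\e^{-W_\infty/K})$. Together with \eqref{split} and \eqref{max}, we obtain
\[
\hP(W^*>3K)\leq C\,\hE\big(1\wedge(W_\infty/K)\big)
\]
with a universal constant $C$. Integrating against $K^{p-2}\dd K$ concludes the proof.
\end{proof}

We now prepare the proof of Theorem~\ref{T2}. The random fields indexed by $x$ that appear below are measurable as maps into $L^1$, and we work with jointly measurable versions.

It is convenient to use a second noise with the same characteristics, in which the center $z\in\R^d$ is replaced by a coordinate $u\in[0,\omega_d]$. A \emph{profile} is a Borel function $t:(0,1]\to[0,\omega_d]$ that vanishes near $0$, and a \emph{chain} is a non-decreasing sequence of profiles. We identify a profile $t$ with the set $\{(u,r):u<t(r)\}$, so that $U(t)$ is defined. If $A_0\subset A_1\subset\cdots$ are admissible sets of balls with $|(A_n)_r|=t_n(r)$, then $(U(A_n))_n$ has the same law as $(U(t_n))_n$.

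Let $\calF(A)$ be the sigma-field generated by the noise in $A$. For the second noise, let $\hP$ be the law which has density $U(A)$ on $\calF(A)$ for every admissible $A$. It is obtained by biasing each of the independent layers $\{2^{-j-1}<r\leq2^{-j}\}$. Under $\hP$, the process $(U(\theta_n))_n$ has the law of $(\widehat U_n)_n$. For the noise on balls, we define $\hP^x$ in the same way, but only for sets $A$ of balls containing $x$.

Given an event $G$, we introduce the truncated weight and its second moment,
\[
F_G(A)\coloneqq U(A)\,\hP(G\mid\calF(A)),\qquad e_G(A)\coloneqq\E\big(F_G(A)^2\big),
\]
and similarly with $\hP^x$. Then $0\leq F_G(A)\leq U(A)$ and $\E(F_G(A))=\hP(G)$. For $A\subset A'$, we have $\E(F_G(A')\mid\calF(A))=F_G(A)$. It follows that
\begin{equation}\label{emono}
e_G(A)\leq e_G(A')\quad\text{and}\quad e_G(A)=\hE\big(U(A)\,\hP(G\mid\calF(A))^2\big)\leq\hE(U(A);G).
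\end{equation}
We shall also use twice the following fact. If $0\leq S_n\leq M_n$, if $M_n\to M_\infty$ a.s.\ and if $(S_n)$ is bounded in $L^2$, then
\begin{equation}\label{trunc}
\E(M_\infty)\geq\limsup_n\E(S_n).
\end{equation}
Indeed, $\E(M_n\wedge L)\geq\E(S_n)-\E(S_n^2)/L$ for every $L>0$.

Let $(b_n)$ be a non-increasing sequence of positive numbers tending to $0$, and let $(t_n)$ be a chain. We say that the pair $(b_n,t_n)$ is \emph{summable} if
\[
\sum_{n\geq 0}(b_n-b_{n+1})\,U(t_n)<\infty\qquad\hP\text{-a.s.}
\]
This property is unaffected by finitely many terms, or by a common shift of the indices. It is also stable under addition of sequences $(b_n)$.

\begin{lemma}\label{Lmono}
If $(b'_n,t'_n)$ is summable, and if $t_n\leq t'_n$ and $b_n\leq Cb'_n$ for all $n$, then $(b_n,t_n)$ is summable.
\end{lemma}

\begin{proof}
Let $G=\{\sum(b'_n-b'_{n+1})U(t'_n)\leq K\}$. By \eqref{emono}, the sequence $e_G(t'_n)$ is non-decreasing and $\sum(b'_n-b'_{n+1})e_G(t'_n)\leq K$. Summation by parts gives
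\[
\sum(b_n-b_{n+1})e_G(t_n)\leq\sum(b_n-b_{n+1})e_G(t'_n)\leq CK.
\]
Hence $\sum(b_n-b_{n+1})U(t_n)\,\hP(G\mid\calF(t_n))^2$ is $\hP$-a.s.\ finite. The martingale $\hP(G\mid\calF(t_n))$ has a positive limit with probability at least $\hP(G)$, and $\hP(G)\to1$ as $K\to\infty$.
\end{proof}

We next introduce cascades. By a \emph{grid}, we mean one of the $2^d$ translates of the family of half-open dyadic cubes by a vector of $\{0,1/3\}^d$. A cube has level $n\geq0$ if its side is $2^{-n}$, and $Q_n(x)$ is the cube of level $n$ containing $x$. Given a chain $(t_n)$, with the convention $t_{-1}=0$, we attach independent weights $w(Q)$ to the cubes, those of level $n$ having the law of $U(t_n\setminus t_{n-1})$. Put
\[
T_n(x)\coloneqq w(Q_0(x))\cdots w(Q_n(x)).
\]
We call the martingale $\int T_n\,\dd\mu$ the \emph{cascade of $\mu$ with chain $(t_n)$}.

Let $\calB(Q)$ be the set of balls containing the cube $Q$, and let $\tau_n(r)\coloneqq|\calB(Q)_r|$ for $Q$ of level $n$. Such a cube lies in a ball of radius $2^{d-n}$, so $\tau_n\geq\theta_{n-d}$.

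\begin{lemma}\label{Lcomp}
Fix a grid, take the chain $(\tau_n)$, and let $N\geq0$. Consider finitely many points $x_i$, numbers $a_i\geq0$ and admissible sets $A_i\supset\calB(Q_N(x_i))$. Then for every convex function $\Phi:[0,\infty)\to[0,\infty)$,
\[
\E\,\Phi\Big(\sum_ia_iT_N(x_i)\Big)\leq\E\,\Phi\Big(\sum_ia_iU(A_i)\Big).
\]
\end{lemma}

\begin{proof}
Let $V,V_1,\dots,V_j$ be i.i.d.\ nonnegative variables with mean $1$. Let $c,\alpha_0,\dots,\alpha_j\geq0$ and $\alpha=\alpha_0+\dots+\alpha_j$. The variable $c+\alpha_0+\sum\alpha_lV_l$ is a convex combination of $c+\alpha$ and of the variables $c+\alpha V_l$. So Jensen's inequality gives
\begin{equation}\label{jensen}
\E\,\Phi\Big(c+\alpha_0+\sum_{l=1}^j\alpha_lV_l\Big)\leq\E\,\Phi(c+\alpha V).
\end{equation}

Partition $\bigcup A_i$ into finitely many cells, according to membership in the sets $A_i$ and $\calB(Q_n(x_i))$, $n\leq N$. Then $U(A_i)$ is the product of the independent variables $U(A)$ over the cells $A\subset A_i$. For a cell $A$, consider the maximal cubes $Q$ among the $Q_n(x_i)$, $n\leq N$, such that $A\subset\calB(Q)$. These cubes are disjoint, and $A\subset A_i$ whenever $x_i$ lies in one of them.

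Take an independent copy of $U(A)$ for each maximal cube. In the $i$-th term of the sum, replace the factor $U(A)$, if present, by the copy attached to the maximal cube containing $x_i$, or by $1$ if there is no such cube. By \eqref{jensen}, applied conditionally on the other factors, this does not increase the expectation.

Do this for each cell in turn. The cells for which a cube $Q$ of level $n\geq1$ is maximal form a partition of $\calB(Q)\setminus\calB(Q')$, where $Q'$ is the parent of $Q$. For $n=0$, they form a partition of $\calB(Q)$. So the product of the copies attached to $Q$ has the law of $w(Q)$, independently for different cubes, and we have arrived at $\sum a_iT_N(x_i)$.
\end{proof}

The next lemma is where Theorem~\ref{T1} is used. Note the shift of the chain in its second part.

\begin{lemma}\label{Ltree}
Fix a grid and a chain $(t_n)$.
\begin{enumerate}
\item[(i)] If the cascade of $\mu$ with chain $(t_n)$ is uniformly integrable, then $(\mu(Q_n(x)),t_n)$ is summable for $\mu$-almost every $x$.
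\item[(ii)] If $(\mu(Q_n(x)),t_n)$ is summable for $\mu$-almost every $x$, then the cascade of $\mu$ with chain $(t_{n+1})$ is uniformly integrable.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\mu$ is a probability measure. Put $b_n(x)=\mu(Q_n(x))$. This sequence tends to $0$, and it is positive for $\mu$-almost every $x$.

(i) View the cubes as individuals, with an additional ancestor whose children are the cubes of level $0$. The type of a cube $Q$ consists of $Q$ and of the product of the weights of the cubes strictly containing it. Its mass is $\mu(Q)$ times this product. The weight $w(Q)$ is drawn when $Q$ reproduces. Then $W_{n+2}=\int T_n\,\dd\mu$.

Under the biased law, the spine is the sequence of cubes containing a point $x$ with law $\mu$. Independently of $x$, the process $(T_n(x))_n$ has the law of $(U(t_n))_n$ under $\hP$. The siblings of $Q_{n+1}(x)$ have total mass $(b_n(x)-b_{n+1}(x))T_n(x)$. The claim thus follows from Theorem~\ref{T1}.

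(ii) We may assume that $t_0=0$, as this changes neither the hypothesis nor the conclusion. Write $U(t_n)=w_1\cdots w_n$ with independent factors. Let
\[
G_x=\Big\{\sum(b_n(x)-b_{n+1}(x))U(t_n)\leq K\Big\},
\]
and put $F_n(x)=F_{G_x}(t_n)$ and $e_n(x)=e_{G_x}(t_n)$. Then $F_n(x)$ is a function of $x$ and of $w_1,\dots,w_n$, and it is a martingale in $n$. By \eqref{emono} and summation by parts,
\begin{equation}\label{abel}
\sum_{n\geq1}b_n(x)\big(e_n(x)-e_{n-1}(x)\big)\leq K.
\end{equation}

In the cascade with chain $(t_{n+1})$, the cubes of level $n-1$ carry copies of $w_n$. Evaluate $F_n(x)$ at the weights of $Q_0(x),\dots,Q_{n-1}(x)$, and put $S_n=\int F_n\,\dd\mu$. This is a martingale with $0\leq S_n\leq\int T_{n-1}\,\dd\mu$ and mean $\int\hP(G_x)\mu(\dd x)$.

Given the weights of lower levels, the contributions to $S_n-S_{n-1}$ of the cubes of level $n-1$ are independent and centered. Split each of these cubes into its $2^d$ children, and use the Cauchy--Schwarz inequality twice. This gives
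\begin{align*}
\E\big((S_n-S_{n-1})^2\big)&\leq2^d\sum_{Q\text{ of level }n}\E\bigg(\Big(\int_Q(F_n-F_{n-1})\,\dd\mu\Big)^2\bigg)\\
&\leq2^d\int b_n(x)\big(e_n(x)-e_{n-1}(x)\big)\,\mu(\dd x).
\end{align*}
By \eqref{abel}, $S$ is bounded in $L^2$. By \eqref{trunc}, the limit of the cascade has mean at least $\int\hP(G_x)\mu(\dd x)$, which tends to $1$ as $K\to\infty$.
\end{proof}

We can now pass from cubes to balls. Put $\beta_n(x)\coloneqq\mu(\{y:|y-x|\leq2^{-n}\})$. For $m\in\Z$, let $R_m$ be the Borel set of points $x$ in the support of $\mu$ such that $(\beta_n(x),\theta_{n+m})$ is summable. Thus $R_0=R$ up to a $\mu$-null set.

\begin{lemma}\label{Lballs}
The sets $R_m$ coincide up to $\mu$-null sets. Moreover, let $D$ be a Borel set such that, for each grid, the cascade of $\mathbf 1_D\mu$ with chain $(\tau_n)$ is uniformly integrable. Then $\mu(D\setminus R)=0$.
\end{lemma}

\begin{proof}
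Let $D$ be either one of the sets $R_j$, or a set as in the second statement, and put $\mu'=\mathbf 1_D\mu$. We claim that there is $m\in\Z$ such that, for each grid,
\begin{equation}\label{claim}
(\mu'(Q_n(x)),\theta_{n+m})\text{ is summable for $\mu'$-almost every }x.
\end{equation}
In the first case, this follows from Lemma~\ref{Lmono} and the bound $\mu'(Q_{n+d}(x))\leq\beta_n(x)$. In the second, it follows from Lemmas \ref{Ltree}(i) and \ref{Lmono}, since $\tau_n\geq\theta_{n-d}$.

Applying parts (ii) and (i) of Lemma~\ref{Ltree} in succession shows that \eqref{claim} also holds with $m+1$. By induction and Lemma~\ref{Lmono}, it holds for every $m\in\Z$.

For $n\geq 0$, the sets $2^{-n}\Z$ and $1/3+2^{-n}\Z$ are at distance $2^{-n}/3$. So for $n\geq3$, the closed ball of radius $2^{-n}$ around $x$ lies in $Q_{n-3}(x)$ for at least one of the grids. By the differentiation theorem for Radon measures \cite[Chapter 2]{Mat}, for $\mu'$-almost every $x$ there is thus a finite $C(x)$ such that
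\[
\beta_n(x)\leq C(x)\sum_{\text{grids}}\mu'(Q_{n-3}(x))\qquad\text{for all }n\geq3.
\]
Lemma~\ref{Lmono} now shows that $\mu(D\setminus R_m)=0$ for every $m$. This proves both statements.
\end{proof}

Say that a measure is \emph{regular} if the total mass of its chaos is a uniformly integrable martingale.

\begin{lemma}\label{Lsuff}
For every Borel set $D\subset R$, the measure $\mathbf 1_D\mu$ is regular.
\end{lemma}

\begin{proof}
We may assume that $D$ has diameter at most $1$. Cover $\R^d\setminus\{0\}$ by finitely many cones $\Gamma_1,\dots,\Gamma_J$, each consisting of the vectors that make an angle at most $\pi/8$ with some axis. Let $\calN_{j,n}(x)$ be the set of balls which contain $x$ and meet the set
\begin{equation}\label{cone}
\{y:y-x\in\Gamma_j,\ |y-x|>2^{-n-1}\}.
\end{equation}
The sets $\calN_{j,n}(x)$ are admissible and increase with $n$. We first check that for some $m$ depending only on $d$,
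\begin{equation}\label{geom}
|\calN_{j,n}(x)_r|\leq\theta_{n+m}(r).
\end{equation}

Put $\rho=2^{-n-1}$. The left-hand side vanishes for $r\leq\rho/2$, so let $r>\rho/2$. Suppose that $x-z=(r-\delta)u$, where $u\in\Gamma_j$ is a unit vector and $0<\delta<\rho/2$. For $y$ in \eqref{cone}, we have $u\cdot(y-z)\geq r-\delta+\rho/\sqrt2>r$. So the ball $(z,r)$ contains $x$ but does not belong to $\calN_{j,n}(x)$. Such centers $z$ fill a volume at least $c\,\omega_dr^{d-1}\rho$, for some $c=c(d)\in(0,1/2]$. By Bernoulli's inequality,
\[
|\calN_{j,n}(x)_r|\leq\omega_dr^d(1-c\rho/r)\leq\omega_d(r-c\rho/d)^d,
\]
which proves \eqref{geom}.

Now let
\[
G_x=\Big\{\sum_{j=1}^J\sum_{n\geq0}\big(\beta_n(x)-\beta_{n+1}(x)\big)\,U(\calN_{j,n}(x))\leq K\Big\}.
\]
By \eqref{geom} and Lemmas \ref{Lballs} and \ref{Lmono}, we have $\hP^x(G_x)\to1$ as $K\to\infty$, for $\mu$-almost every $x\in D$. Define $F_x=F_{G_x}$ and $e_x=e_{G_x}$ by means of $\hP^x$, and put
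\[
S_\epsilon=\int_DF_x(A_\epsilon(x))\,\mu(\dd x)\leq\int_DU(A_\epsilon(x))\,\mu(\dd x).
\]

Let $x\neq y$ be points of $D$, and put $A=A_\epsilon(x)\cap A_\epsilon(y)$. The variables $F_x(A_\epsilon(x))$ and $F_y(A_\epsilon(y))$ are independent given $\calF(A)$. Hence
\[
\E\big(F_x(A_\epsilon(x))F_y(A_\epsilon(y))\big)=\E\big(F_x(A)F_y(A)\big)\leq\tfrac12\big(e_x(A)+e_y(A)\big).
\]
If $y-x\in\Gamma_j$ and $2^{-n-1}<|y-x|\leq2^{-n}$, then $A\subset\calN_{j,n}(x)$. In that case \eqref{emono} gives $e_x(A)\leq\hE^x(U(\calN_{j,n}(x));G_x)$. By symmetry, and since $\mu$ has no atoms,
\[
\E(S_\epsilon^2)\leq\int_D\sum_{j,n}\big(\beta_n(x)-\beta_{n+1}(x)\big)\,\hE^x\big(U(\calN_{j,n}(x));G_x\big)\,\mu(\dd x)\leq K\mu(D).
\]
By \eqref{trunc}, the limiting mass of the chaos of $\mathbf 1_D\mu$ has mean at least $\int_D\hP^x(G_x)\mu(\dd x)$. This tends to $\mu(D)$ as $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
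By Kahane's decomposition theorem for products of independent weights \cite{Kah87}, there is a Borel set $D$ such that $\mathbf 1_D\mu$ is regular and the chaos of $\mathbf 1_{D^c}\mu$ tends to $0$ a.s. In particular $\E(M_0)=\mu(D)$. By Lemma~\ref{Lsuff}, the measure $\mathbf 1_{R\setminus D}\mu$ is regular, so it must vanish. It remains to show that $\mu(D\setminus R)=0$, and we may assume that $\mu(D)>0$.

Fix a grid, $N\geq0$ and $\epsilon\leq2^{-N-1}$, so that $\calB(Q_N(x))\subset A_\epsilon(x)$ for every $x$. Apply Lemma~\ref{Lcomp} to $j$ independent points with law $\mathbf 1_D\mu/\mu(D)$, with $a_i=\mu(D)/j$ and $\Phi=(\cdot-K)_+$. Letting $j\to\infty$, the law of large numbers in $L^1$ yields
\[
\E\Big(\int_DT_N\,\dd\mu-K\Big)_+\leq\E\Big(\int_DU(A_\epsilon(x))\,\mu(\dd x)-K\Big)_+ .
\]
The right-hand side tends to $0$ as $K\to\infty$, uniformly in $\epsilon$. So the cascade of $\mathbf 1_D\mu$ with chain $(\tau_n)$ is uniformly integrable, and Lemma~\ref{Lballs} gives $\mu(D\setminus R)=0$.
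\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Take $\Lambda=0$ and $\sigma^2(\dd r)=\gamma^2\omega_d^{-1}r^{-d-1}\dd r$. Then $\gamma^{-1}\log U(A_\epsilon(x))$ is a Gaussian field with covariance
\[
K^\epsilon(x,y)=\log^+\frac1{|x-y|\vee\epsilon}+O(1).
\]
Thus there is a constant $C'$ with the following two properties. Each $K_k$ is at most $K^\epsilon+C'$ for small $\epsilon$, and each $K^\epsilon$ is at most $K_k+C'$ for large $k$.

Kahane's inequality \cite{Kah85} states that increasing the covariance pointwise increases the total mass of the chaos in the convex order. Adding a constant to the covariance multiplies the mass by an independent lognormal variable. We apply this to the functions $(\cdot-K)_+$ and $-(\cdot\wedge1)$. It follows that uniform integrability, as well as convergence to $0$ in probability, holds for the variables in the statement if and only if it holds for $M$. By Theorem~\ref{T2}, it suffices to prove that for $\mu$-almost every $x$, we have $x\in R$ if and only if $f_x$ is an upper function.

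The variance of $\gamma^{-1}\log U(t)$ for the profile $t(r)=\omega_d(r-\rho)_+^d$ is continuous and decreasing in $\rho\in(0,1]$, and it equals $\log(1/\rho)+O(1)$. Choose $\rho$ so that this variance is $n\log2$, and call $t_n$ the corresponding profile. Then $\theta_{n-m}\leq t_n\leq\theta_{n+m}$ for some $m$. Under $\hP$, the process $(U(t_n))_n$ has the law of $(V_{n\log2})_n$, where $V_s=\exp(\gamma B_s+\gamma^2s/2)$. By Lemmas \ref{Lmono} and \ref{Lballs}, for almost every $x$ the three conditions ``$x\in R$'', ``$(\beta_n(x),t_n)$ is summable'' and ``$(\beta_n(x),t_{n+1})$ is summable'' are equivalent. Note also that
\[
\mu(\{y:|y-x|\leq\e^{-s}\})\,V_s=\exp\big(\gamma(B_s-f_x(s))\big).
\]

By the Cameron--Martin theorem, the laws of $(B_s)_{s\geq1}$ and $(B_s+s^{1/4})_{s\geq1}$ are equivalent. So if $B_s-f_x(s)$ is a.s.\ bounded above, then so is $B_s+s^{1/4}-f_x(s)$. In that case $f_x$ is an upper function and $\sum\beta_n(x)V_{n\log2}<\infty$ a.s. In particular, if $f_x$ is an upper function, then $(\beta_n(x),t_n)$ is summable.

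Conversely, suppose that $\Sigma=\sum(\beta_n(x)-\beta_{n+1}(x))V_{(n+1)\log2}$ is a.s.\ finite. Let $\zeta$ be the first time $s$ at which $\beta_{\lfloor s/\log2\rfloor}(x)V_s\geq K$. Since $1/V$ is a martingale, given $\zeta<\infty$ the process $V$ stays above $V_\zeta/2$ after time $\zeta$ with probability at least $1/2$. On this event $\Sigma\geq K/2$. Hence $\P(\zeta<\infty)\leq2\P(\Sigma\geq K/2)$, which tends to $0$ as $K\to\infty$. So $B_s-f_x(s)$ is a.s.\ bounded above, and $f_x$ is an upper function by the preceding paragraph.
\end{proof}

It remains to treat the covering problem. We use the standard dyadic cubes of $\T^d$. For a probability measure $\eta$ on $\T^d$ and $a\geq1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{energy}
\eta\otimes\eta\big(|x-y|\leq a2^{-n}\big)\leq C_a\sum_{Q\text{ of level }n}\eta(Q)^2,
\end{equation}
where $C_a$ depends only on $a$ and $d$. The sum on the right is at least $2^{-nd}$ and at most $\eta\otimes\eta(|x-y|\leq\sqrt d\,2^{-n})$. So the function $\phi(\rho)=\eta\otimes\eta(|x-y|\leq\rho)$ satisfies
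\[
\phi(2\rho)\leq C\phi(\rho)\ \text{ for }\rho>0,\qquad\phi(\rho)\geq c\rho^d\ \text{ for }\rho\leq1.
\]
The energy $\iint k(|x-y|)\,\eta(\dd x)\eta(\dd y)$ equals $1+\int\phi\,\dd(-k)$. Therefore its finiteness is unaffected if $k$ is replaced by $k(c\,\cdot)$ for some $c>0$. Moreover, if some $\eta$ has finite energy, then so does Lebesgue measure. This shows that the second assertion of Theorem~\ref{T3} follows from the first.

\begin{proof}[Proof of Theorem \ref{T3}]
Put $v_n=r_n^d$. Suppose first that some $\eta$ on $E$ has finite energy. Then $k(\rho)=O(\rho^{-d})$. Since $k(r_n/2)\geq\exp(2^{-d}nv_n)$, we get $v_n=O(n^{-1}\log n)$, so $\sum v_n^2<\infty$.

Let $\Delta$ be the diameter of $\mathcal C$. Slicing along lines parallel to $x-y$, we see that the probability that $z_n+r_n\mathcal C$ contains both $x$ and $y$ is at most
\[
v_n\Big(1-\frac{|x-y|}{r_n\Delta}\Big)_+\leq\Big(r_n-\frac{|x-y|}{d\Delta}\Big)_+^d .
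\]
It follows that the martingale
\[
\int\prod_{j\leq n}\frac{\ind{x\notin z_j+r_j\mathcal C}}{1-v_j}\,\eta(\dd x)
\]
has second moment at most $C\iint k(|x-y|/(d\Delta))\,\eta(\dd x)\eta(\dd y)<\infty$. With positive probability it never vanishes, and then $E$ is not covered, by compactness.

Suppose now that every $\eta$ on $E$ has infinite energy. We first dispose of the case where $v_n>n^{-9/10}$ for infinitely many $n$. For such $n$, divide the torus into $O(1/v_n)$ cubes, each lying in a translate of $(r_n/2)\mathcal C$. Each of the first $n$ sets contains a given cube with probability at least $2^{-d}v_n$. So these sets fail to cover the torus with probability $O(n\exp(-2^{-d}n^{1/10}))$, and $E$ is a.s.\ covered.

We may thus assume that $\sum n^{-1/3}v_n<\infty$. Consider the Poisson model in which, independently for each $n$, we place uniformly a Poisson number of translates of $r_n\mathcal C$, with mean $1-n^{-1/3}$. Its kernel
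\[
k'(\rho)=\exp\sum_n(1-n^{-1/3})(r_n-\rho)_+^d
\]
is bounded below by a positive multiple of $k$. We claim that $E$ is a.s.\ covered in this model.

For a family $A$ of homothets of $\mathcal C$, let $\Pi(A)$ be the mean number of Poisson sets in $A$. Put $U(A)=\e^{\Pi(A)}$ if no Poisson set belongs to $A$, and $U(A)=0$ otherwise. Let $\calB(Q)$ now be the family of homothets containing $Q$. Put $k_n=\exp\Pi(\calB(Q))$ for $Q$ of level $n$, so that $k_0=1$. There is $a\geq1$ such that each cube of level $n$ lies in a translate of $a2^{-n}\mathcal C$. By convexity of $\mathcal C$, this gives $k_n\geq k'(a2^{-n})$.

If $E$ is not covered, then for each $N$ the sum of $U(\calB(Q))$ over the cubes $Q$ of level $N$ meeting $E$ is positive. The proof of Lemma~\ref{Lcomp} makes no use of the shape of the sets, and the indicator function of $\{0\}$ is convex on $[0,\infty)$. So the lemma bounds the probability that this sum is positive by the corresponding probability for independent weights. In other words, the probability that $E$ is not covered is at most the probability of survival for an independent percolation on the tree of the cubes meeting $E$. In this percolation, a cube of level $n$ is connected to the root with probability $1/k_n$.

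Lyons' theorem \cite{Lyo92} states that an independent percolation on a locally finite tree survives with positive probability if and only if some probability measure on the rays has finite energy. Here the kernel at two rays is the inverse of the probability that their common part is open. Thus, if the claim fails, there is a probability measure $\eta'$ on the rays such that
\[
\sum_{n\geq1}(k_n-k_{n-1})\sum_{Q\text{ of level }n}\eta'(Q)^2<\infty,
\]
where $\eta'(Q)$ is the mass of the rays through $Q$.

Each ray determines a point of $E$. Let $\eta$ be the image of $\eta'$ under this map. The bound \eqref{energy} remains valid with $\eta'(Q)$ on the right-hand side, and
\[
k'(|x-y|)\leq1+\sum_{n\geq1}(k_n-k_{n-1})\ind{|x-y|\leq2a2^{-n}} .
\]
So $\eta$ has finite energy for $k'$, and hence for $k$. This contradiction proves the claim.

Finally, let $N_n$ be the number of Poisson sets with index at most $n$. Its mean is $n-\frac32n^{2/3}+O(1)$, so a.s.\ $N_n\leq n$ for all large $n$. With positive probability there is no set with index below any prescribed bound, independently of the remaining sets. Hence the event $\{N_n\leq n\text{ for all }n\}$ has positive probability. List the Poisson sets by increasing index. Their translation vectors are independent, uniform and independent of this event, so we may take them to be $z_1,z_2,\dots$ On this event, the $j$-th set has index at least $j$, and is therefore contained in $z_j+r_j\mathcal C$. By the claim, the sets $z_j+r_j\mathcal C$ cover $E$ almost surely.
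\end{proof}

\end{document}
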